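\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\let\al=\alpha
\let\om=\omega
\let\pa=\partial
\let\ep=\epsilon
\let\ls=\lesssim
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}

\title[Linear inviscid damping for shear flows of finite type]{Sharp linear inviscid damping for shear flows of finite type}
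\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of linear inviscid damping for the 2-D Euler equations around smooth shear flows in a finite channel. Suppose that the critical points of the profile have finite order and that there are no embedded eigenvalues. If all critical points are interior and nondegenerate, then the velocity decays like $t^{-1}$ for $H^1$ vorticity, and its vertical component like $t^{-2}$ for $H^2$ vorticity. In every other case vorticity depletion fails at some critical point, and the sharp rates are $t^{-3/(2N)}$ and $t^{-5/(2N)}$, where $N$ is the largest order of a critical point. If either hypothesis is dropped, no algebraic rate holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb T=\R/2\pi\mathbb Z$ and $I=[-1,1]$. We study the Euler equations in the channel $\mathbb T\times I$ with impermeable walls, linearized at a shear flow $(u(y),0)$:
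\begin{equation}\label{eq:lin}
\pa_t\om+\cL\om=0,\qquad \om|_{t=0}=\om_0,\qquad \cL=u(y)\pa_x+u''(y)\pa_x(-\Delta)^{-1}.
\end{equation}
The stream function $\psi=(-\Delta)^{-1}\om$ vanishes on the walls, and the velocity is $V=(V^1,V^2)=(\pa_y\psi,-\pa_x\psi)$.

Inviscid damping goes back to Orr \cite{Orr}. For the Couette flow $u=y$, mixing makes $V$ decay like $t^{-1}$ and $V^2$ like $t^{-2}$. We call these the Orr rates. Wei, Zhang and Zhao \cite{WZZ1} proved them for monotone flows without embedded eigenvalues; see also \cite{Jia}. Nonlinear results near monotone flows are in \cite{BM,MZ}.

Mixing is weaker near a critical point of $u$. Bouchet and Morita \cite{BoM} predicted that the nonlocal term in $\cL$ removes the vorticity from stationary streamlines and thereby restores the Orr rates. Wei, Zhang and Zhao \cite{WZZ} proved this depletion for the class $\cK$ of flows whose critical points are all interior and nondegenerate. For symmetric flows with one critical point they obtained
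\begin{equation}\label{eq:orr}
\|V(t)\|_{L^2}\le \frac{C}{\langle t\rangle}\|\om_0\|_{H^{-1/2}_xH^1_y},\qquad
\|V^2(t)\|_{L^2}\le \frac{C}{\langle t\rangle^2}\|\om_0\|_{H^{1/2}_xH^2_y},
\end{equation}
and they asked whether such rates hold throughout $\cK$. The Kolmogorov flow was treated in \cite{WZZ2}. Ionescu, Iyer and Jia \cite{IIJ} removed the symmetry for flows with one nondegenerate critical point and $H^4$ data, and noted that their argument applies to several such points. Bian and Grenier \cite{BG1} obtained pointwise bounds with logarithmic losses for nondegenerate critical points on distinct levels. Recently, Beekie, Chen and Jia \cite{BCJ} proved optimal pointwise damping and depletion on the torus, for two nondegenerate critical points and $H^4$ data.

Much less is known for degenerate critical points. Bian and Grenier describe the local solutions of the Rayleigh equation near such points \cite{BG2}, and remark in \cite{BG1} that their technique could handle them. Certain mildly degenerate flows are treated perturbatively in \cite{CZ}. To our knowledge, the damping rate at a degenerate critical point, or at a critical point on the wall, has not been determined.

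In this paper we treat all real profiles $u\in C^\infty(I)$. Let $\cC=\{p\in I:u'(p)=0\}$. The \emph{order} $n_p\ge2$ of $p\in\cC$ is the order of vanishing of $u-u(p)$ at $p$. We say that $u$ is of \emph{finite type} if every $n_p$ is finite. Then $\cC$ is finite, and if it is nonempty we put
\[
N=\max_{p\in\cC}n_p .
\]
Every nonconstant analytic profile is of finite type. We call $p\in\cC$ \emph{exceptional} if $n_p\ge3$ or $p=\pm1$. Thus $u\in\cK$ exactly when there are no exceptional points. Embedded eigenvalues are understood as in \cite{WZZ}; see Definition \ref{def:emb}. We denote by $P_\cL$ the spectral projection to the discrete eigenvalues.

\begin{theorem}\label{thm:main}
Let $u$ be of finite type, and assume that $\cL$ has no embedded eigenvalues. Let $\int_{\mathbb T}\om_0\,dx=0$ and $P_\cL\om_0=0$. Then the following hold for $t\ge0$, with $C$ depending only on $u$.
\begin{itemize}
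\item[1.] If $u\in\cK$, then \eqref{eq:orr} holds.
\item[2.] If $u\notin\cK$, then
\begin{align*}
\|V(t)\|_{L^2}&\le C\langle t\rangle^{-\frac3{2N}}\|\om_0\|_{H_x^{-3/(2N)}H^1_y},\\
\|V^2(t)\|_{L^2}&\le C\langle t\rangle^{-\frac5{2N}}\|\om_0\|_{H_x^{1-5/(2N)}H^2_y}.
\end{align*}
\item[3.] If $\om_0\in L^2$, then $C^{-1}\|\om_0\|_{L^2}\le\|\om(t)\|_{L^2}\le C\|\om_0\|_{L^2}$, and $\om(t,x+tu(y),y)$ converges in $L^2$ as $t\to+\infty$.
\end{itemize}
\end{theorem}

These estimates are optimal.

\begin{theorem}\label{thm:sharp}
Under the assumptions of Theorem \ref{thm:main}, let $\om_0=e^{i\al x}f(y)$ with $\al\ge1$ and $0\ne f\in H^2(I)$.
\begin{itemize}
\item[1.] We have $\liminf_{t\to\infty}t\|V(t)\|_{L^2}>0$ and $\liminf_{t\to\infty}t^2\|V^2(t)\|_{L^2}>0$.
\item[2.] If $f(p)\neq0$ at an exceptional point $p$ of order $N$, then for large $t$,
\[
\|V(t)\|_{L^2}\ge c_1(\al t)^{-\frac3{2N}},\qquad \|V^2(t)\|_{L^2}\ge c_1\al(\al t)^{-\frac5{2N}},
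\]
where $c_1>0$ depends only on $u$, $|f(p)|$ and $\|f\|_{H^2}$. If $u\notin\cK$, such data exist for every $\al$.
\end{itemize}
Moreover, if $\cC\ne\emptyset$, none of the Sobolev exponents in $x$ in parts 1 and 2 of Theorem \ref{thm:main} can be lowered.
\end{theorem}

Both hypotheses on $u$ are also necessary.

\begin{theorem}\label{thm:nec}
Let $\al\ge1$. Suppose that $u$ is not of finite type, or that it is of finite type and has an embedded eigenvalue at wave number $\al$. Then there is a nonzero bounded linear functional $\ell$ on $H^1(I)$, vanishing on all discrete modes, with the following property. If $\om_0=e^{i\al x}f(y)$ and $\ell(f)\ne0$, then
\[
\limsup_{t\to\infty}t^\gamma\|V^2(t)\|_{L^2}=\infty\qquad\text{for every }\gamma>0 .
\]
\end{theorem}

We make a few comments on these theorems.
\begin{itemize}
\item[1.] Part 1 of Theorem \ref{thm:main} answers the question of \cite{WZZ} for smooth profiles, in the original norms. Critical values may coincide with each other or with $u(\pm1)$. By Theorems \ref{thm:sharp} and \ref{thm:nec}, the Orr rates hold for no smooth profile outside $\cK$.
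\item[2.] The profiles $y^n$ ($n\ge3$) and $(1+y)^n$ ($n\ge2$) have neither discrete nor embedded eigenvalues (Section \ref{sec:spec}). For them the sharp rates $t^{-3/(2n)}$ and $t^{-5/(2n)}$ are unconditional.
\item[3.] A passive scalar decays in $H^{-1}$ only like $t^{-1/N}$; see for instance \cite{AB}. So the nonlocal term enhances the damping even when there is no depletion.
\item[4.] Growth caused by embedded eigenvalues of monotone flows is studied in \cite{LRWZ}.
\item[5.] We take $u$ smooth, whereas $C^4$ suffices in \cite{WZZ,IIJ}. Our estimates are in $L^2$ and do not contain the pointwise bounds of \cite{BCJ}. When $\cC=\emptyset$, \cite{WZZ1} needs less regularity in $x$.
\end{itemize}

\section{Persistence of the vorticity at exceptional streamlines}

By conjugation it suffices to consider wave numbers $\al\ge1$. From now on $s=\al t$, and $f,\om(s),\psi(s),V(s)$ denote the $\al$-th Fourier coefficients in $x$ of $\om_0,\om,\psi,V$. Put
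\[
A=\al^2-\pa_y^2,\qquad L=u+u''A^{-1},
\]
where powers of $A$ are taken with Dirichlet conditions. Then $\om(s)=e^{-isL}f$ and
\[
\psi=A^{-1}\om,\qquad \|V\|_{L^2}=\|A^{-1/2}\om\|_{L^2},\qquad \|V^2\|_{L^2}=\al\|\psi\|_{L^2}.
\]
Duhamel's formula reads
\begin{equation}\label{eq:duh}
\om(s)=e^{-isu}f-iu''\int_0^se^{-i(s-s')u}\psi(s')\,ds' .
\end{equation}
At an exceptional point $u''(p)\psi(s,p)=0$, so $|\om(s,p)|=|f(p)|$ for all $s$. The next lemma shows that the vorticity also survives nearby.

\begin{lemma}\label{lem:low}
Let $u'(p)=0$ and $|u''(y)|\le C_0|y-p|^{n-2}$ for some $n\ge2$. For $f\in H^1$ and $0<\varrho\le1/\al$,
\begin{align*}
&C\min\big\{\varrho^{-3/2}\|V(s)\|_{L^2},\ \varrho^{-5/2}\|\psi(s)\|_{L^2}\big\}\\
&\quad\ge|f(p)|-C(\varrho^{1/2}+s\varrho^n)\|f\|_{H^1}-C\varrho^{n-3}\int_0^s\|\psi(s')\|_{L^1(|y-p|<\varrho)}ds',
\end{align*}
where $C$ depends only on $C_0$.
\end{lemma}

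\begin{proof}
Take a smooth $\varphi\ge0$ supported in $(-1,1)\cap(p-\varrho,p+\varrho)$, with $\int\varphi=1$ and $|\pa^i\varphi|\le C\varrho^{-1-i}$ for $i\le2$. Then $\|A^{k/2}\varphi\|_{L^2}\le C\varrho^{-k-1/2}$ for $k=1,2$. On the support of $\varphi$ we have $|u-u(p)|\le C\varrho^n$ and $|f-f(p)|\le\varrho^{1/2}\|f\|_{H^1}$. Now integrate \eqref{eq:duh} against $\varphi$.
\end{proof}

The choice $\varrho\sim s^{-1/N}$ explains the exponents $3/(2N)$ and $5/(2N)$. The main task is to show that no slower contribution exists.

\section{Sketch and key ideas of the proof}

For $c\notin\Ran u$ we have $A^{-1}(L-c)^{-1}f=\Phi_f(\cdot,c)$, where
\begin{equation}\label{eq:ray}
R_c\Phi_f=\frac f{u-c},\qquad \Phi_f(\pm1,c)=0,\qquad R_c=A+\frac{u''}{u-c}.
\end{equation}

The first step is a limiting absorption principle in weighted energy spaces, uniform in $\al$. Near a critical point of order $n$ the potential looks like $n(n-1)(y-p)^{-2}$. Together with Hardy's inequality this gives coercivity for the weights $|y-p|^a$ with $|a|<n-\frac12$. Concentration at the scale $|c-u(p)|^{1/n}$ is excluded by a blow-up argument. That argument comes from \cite{WZZ}, and the use of the inverse square potential as a main term comes from \cite{IJ,IIJ}, where $n=2$. For general $n$ the limit problem is handled by Fj{\o}rtoft's argument \cite{Fj}.

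The second step is the identity
\[
\int\om(s)\varphi\,dy=\int e^{-isu}\Lambda_1f\,\Lambda_2\varphi\,dy,
\]
where $\Lambda_1,\Lambda_2$ are built from the values of $\Phi$ on the critical layer. It is a form of the dual method of \cite{WZZ} that needs no symmetry. We estimate $\Lambda_1,\Lambda_2$ by commuting \eqref{eq:ray} with $\pa_c+\pa_y/u'$, a derivative also used in \cite{WZZ,BCJ}. The estimates are square summable over dyadic values of $|c-u(p)|$. This avoids the loss of a derivative or of a logarithm.

Finally, at a nondegenerate interior point the low order Taylor terms of $f$ are absorbed by $u''$, as in \cite{WZZ,IIJ}. At an exceptional point this is impossible, and we split $f$ at the scale $s^{-1/N}$ instead.

In Sections \ref{sec:spec}--\ref{sec:decay}, $u$ is of finite type. The constants in $\ls$ and $\approx$ depend only on $u$ and on fixed exponents, unless stated otherwise. The pairing $\langle\cdot,\cdot\rangle$ is bilinear.

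\section{Spectral analysis of the linearized operator}\label{sec:spec}

Since $u''A^{-1}$ is compact, the spectrum of $L$ outside $\Ran u$ consists of isolated eigenvalues of finite multiplicity, the \emph{discrete} eigenvalues. Their generalized eigenfunctions, the discrete modes, are smooth. For real $c$, away from the critical points in $u^{-1}(c)$,
\[
\frac1{u-c-i0}=\mathrm{p.v.}\frac1{u-c}+i\pi\sum_{u(z)=c,\ u'(z)\neq0}\frac{\delta_z}{|u'(z)|}.
\]

\begin{definition}\label{def:emb}
A number $c\in\Ran u$ is an embedded eigenvalue at wave number $\al$ if there is $0\ne\psi_*\in H^1_0$ such that $\psi_*/(u-c)$ is bounded near $\cC\cap u^{-1}(c)$ and
\[
\int(\psi_*'\varphi'+\al^2\psi_*\varphi)\,dy+\int\frac{u''\psi_*\varphi}{u-c-i0}\,dy=0\qquad\text{for all }\varphi\in H^1_0 .
\]
We say that $\cL$ has no embedded eigenvalues if there is none for any $\al\ge1$.
\end{definition}

For $u\in\cK$ this is Definition 5.1 of \cite{WZZ}.

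\begin{lemma}\label{lem:uniq}
Let $c_0\in\Ran u$ and $\cC_0=\cC\cap u^{-1}(c_0)$. Let $0\ne\Phi\in H^1_{loc}(I\setminus\cC_0)$ vanish on $\{\pm1\}\setminus\cC_0$ and solve $R_{c_0+i0}\Phi=0$ off $\cC_0$. If $|y-p|^{a_p-1}\Phi\in L^2$ near each $p\in\cC_0$, where $a_p<n_p-\frac12$, then $c_0$ is an embedded eigenvalue.
\end{lemma}

\begin{proof}
On each side of $p$, the equation
\[
\phi_1(y)=1+\al^2\int_p^y\frac{1}{(u(y')-c_0)^2}\int_p^{y'}(u-c_0)^2\phi_1\,dz\,dy'
\]
is locally solvable by contraction. Then $\phi=(u-c_0)\phi_1$ solves the Rayleigh equation, with $|\phi|\approx|y-p|^{n_p}$ and $\phi'=O(|y-p|^{n_p-1})$. A second solution $\phi\int\phi^{-2}$ has size $|y-p|^{1-n_p}$ and violates the integrability assumption. So $\Phi$ is a multiple of $\phi$ on each side. Hence $\Phi/(u-c_0)$ is bounded near $p$, $\Phi'(p\pm)=0$, and the equation holds across $p$.
\end{proof}

\begin{lemma}\label{lem:model}
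Let $U(Y)=\mu Y^n$ with $\mu\in\R\setminus\{0\}$ and $n\ge2$. Let $\Omega$ be an interval and $\al_*\ge0$, with $\al_*>0$ if $\Omega$ is bounded. Let $c_*\ne0$ and $\operatorname{Im}c_*\ge0$. If $\Phi\in H^1_0(\Omega)$ solves
\begin{equation}\label{eq:model}
-\Phi''+\al_*^2\Phi+\frac{U''}{U-c_*-i0}\Phi=0,
\end{equation}
then $\Phi=0$.
\end{lemma}

\begin{proof}
Test with $\overline\Phi$. If $\operatorname{Im}c_*>0$, the imaginary part gives $\int U''|\Phi|^2|U-c_*|^{-2}=0$. The real part then becomes
\[
\int|\Phi'|^2+\al_*^2|\Phi|^2+\frac{U''U|\Phi|^2}{|U-c_*|^2}=0 .
\]
Since $U''U\ge0$, we get $\Phi=0$.

If $c_*$ is real, then $U''$ has the sign of $c_*$ at every zero of $U-c_*$. So the imaginary part shows that $\Phi$ vanishes at these zeros. By Hardy's inequality $\Phi\in H^2_{loc}$, and integration by parts gives
\[
\int\Big|\Phi'-\frac{U'}{U-c_*}\Phi\Big|^2+\al_*^2|\Phi|^2=0 .
\]
This settles the case $\al_*>0$. If $\al_*=0$, then $\Phi$ is a multiple of $U-c_*$ between the zeros. The multiples agree because $\Phi\in C^1$, and they vanish because $\Omega$ is unbounded.
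\end{proof}

For $u=y^n$ and $u=(1+y)^n$, Lemma \ref{lem:model} excludes all eigenvalues $c\neq0$, discrete or embedded. The value $c=0$ is excluded by $u''/u\ge0$.

\section{The limiting absorption principle}\label{sec:lap}

\subsection{Local scales}
Fix a level $c_0\in\Ran u$, and put
\[
\cC_0=\cC\cap u^{-1}(c_0),\qquad \cZ=u^{-1}(c_0)\setminus\cC_0,\qquad \cE=\cZ\cap\{\pm1\}.
\]
Set $n_z=1$ for $z\in\cZ$. Choose $\eta_0\in(0,1)$ so that the intervals $U_z=\{y\in I:|y-z|\le\eta_0\}$, $z\in u^{-1}(c_0)$, are disjoint and contain no critical point or endpoint other than $z$. We also require $|u-c_0|\approx|y-z|^{n_z}$ and $|u'|\approx|y-z|^{n_z-1}$ on $U_z$, and $u''\neq0$ on $U_z$ if $n_z=2$.

Let $0<\delta\le\delta_0$, with $\delta_0$ small, and let
\[
c\in\Gamma_\delta=\{c:\operatorname{Im}c>0,\ \delta\le|c-c_0|\le3\delta\}.
\]
For $p\in\cC_0$ put $r_p=\delta^{1/n_p}$. For a family of exponents $a=(a_p)_{p\in\cC_0}$ put
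\[
\rho^a=\prod_{p\in\cC_0}\big((y-p)^2+r_p^2\big)^{a_p/2},\qquad d^a=\prod_{p\in\cC_0}|y-p|^{a_p}.
\]
A number in the exponent means the constant family, and empty products equal $1$. We write $n=(n_p)$ and $m=\rho^n$, so that $m\gtrsim\delta$.

Fix a small $\kappa>0$ such that, on $U_p$, $|u-c_0|\le\delta/2$ for $|y-p|\le2\kappa r_p$ and $|u-c_0|\ge4\delta$ for $|y-p|\ge r_p/\kappa$. The \emph{cores} are the sets $\{|y-p|\le\kappa r_p\}$. The \emph{layer intervals} are the parts in $I$ of
\[
\{2\kappa r_p\le\pm(y-p)\le r_p/\kappa\}\quad(p\in\cC_0),\qquad \{|y-z|\le\eta_0/2\}\quad(z\in\cZ).
\]
Outside the layer intervals, $|u-c|\approx m$. On a layer interval $Q$ we have $|Q|\approx\rho$ and $|u'|\approx m/\rho$. Hence
\begin{equation}\label{eq:layer}
m|y-y_*|/\rho\ls|u-c|\ls m\quad\text{on }Q,
\end{equation}
where $y_*$ minimizes $|u-\operatorname{Re}c|$ on $Q$.

Let $\zeta$ be a smooth cutoff with $|\pa^i\zeta|\ls\rho^{-i}$. We take it equal to $1$ on the layer intervals, and supported in the sets $U_z$, $z\in\cZ$, and $\{\kappa r_p<|y-p|<2r_p/\kappa\}$. Put $b=\zeta/u'$. The functions $\rho,m,\zeta,b$ depend on $\delta$ but not on $c$. Write $\mathfrak a\in S(M)$ if $|\pa_y^i\pa_c^j\mathfrak a|\ls M\rho^{-i}m^{-j}$ for all $i,j$. Then
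\begin{equation}\label{eq:symb}
b\in S(\rho/m),\qquad u''\in S(m/\rho^2),\qquad \mathfrak g:=\frac{1-\zeta}{u-c}\in S(1/m).
\end{equation}

For $w$ a constant multiple of some $\rho^a$, define
\[
\|\Phi\|_w^2=\int w^2\big(|\Phi'|^2+(\al^2+\rho^{-2})|\Phi|^2\big)dy,\qquad
\|F\|_w^*=\sup_{\varphi\in H^1_0,\ \|\varphi\|_{1/w}\le1}|\langle F,\varphi\rangle| .
\]
We call $w$ \emph{admissible} if $|a_p|<n_p-\frac12$ for all $p\in\cC_0$.

Let $\mathfrak l=1+|\log(|u-c|/m)|$. Since $\frac1{u-c}=b\,\pa_y\log\frac{u-c}m+O(1/m)$, integration by parts gives
\begin{equation}\label{eq:ibp}
\Big|\int\frac{v\,dy}{u-c}\Big|\ls\int\frac{\mathfrak l}m\big(|v|+\rho|v'|\big)dy+|\log\delta|\sum_{\sigma\in\cE}|v(\sigma)| .
\end{equation}
Divide $I$ into cells $Q$ with $|Q|\approx\rho$ on $Q$. By \eqref{eq:layer}, $\|\mathfrak l\|_{L^2(Q)}\ls\rho^{1/2}$. Moreover,
\[
\rho\|v\|^2_{L^\infty(Q)}\ls\|v\|_{L^2(Q)}\big(\|v\|_{L^2(Q)}+\rho\|v'\|_{L^2(Q)}\big).
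\]
Apply \eqref{eq:ibp} to products and sum over the cells. This yields
\begin{gather}
\Big\|\frac F{u-c}\Big\|^*_w\ls\Big\|\frac{w\rho}m\big(|F|+\rho|F'|\big)\Big\|_{L^2},\label{eq:form}\\
\Big|\int\frac{\zeta u''|v|^2}{u-c}dy\Big|\ls\|v\|_1^{3/2}\|v/\rho\|_{L^2(B)}^{1/2}\qquad(v\in H^1_0).\label{eq:form2}
\end{gather}
Here $\|\cdot\|_1$ is the norm with $w=1$, and $B$ is the union of the cells meeting $\operatorname{supp}\zeta$.

\subsection{The uniform estimate}

\begin{proposition}\label{prop:lap}
Let $w=\rho^a$ be admissible. There are $\delta_0,\eta>0$ such that for all $\al\ge1$, $\delta\le\delta_0$, $c\in\Gamma_\delta$ and $\Phi\in H^1_0$,
\begin{equation}\label{eq:lap0}
\|\Phi\|_w\ls\|R_c\Phi\|^*_w+\|\Phi\|_{L^2(I_\eta)},\qquad I_\eta=\{y\in I:\operatorname{dist}(y,\cC_0)\ge\eta\}.
\end{equation}
If $\cL$ has no embedded eigenvalues, then $\delta_0$ can be chosen so that
\begin{equation}\label{eq:lap}
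\|\Phi\|_w\ls\|R_c\Phi\|^*_w .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Coercivity at intermediate scales. With $v=w\Phi$,
\[
\operatorname{Re}\langle R_c\Phi,w^2\overline\Phi\rangle=\int|v'|^2+\Big(\al^2-\frac{w'^2}{w^2}\Big)|v|^2+\operatorname{Re}\int\frac{u''|v|^2}{u-c}.
\]
Since $\rho^{1/2}$ is smooth and positive, we have the Hardy inequality
\[
\int|v'|^2\ge-\int\rho^{-1/2}(\rho^{1/2})''|v|^2 .
\]
The functions $-\rho^{-1/2}(\rho^{1/2})''$, $w'^2/w^2$ and $\mathfrak gu''$ are $O(\rho^{-2})$ on $I$. On $\{r_p/\eta\le|y-p|\le\eta\}$, after multiplication by $(y-p)^2$, they equal $\frac14$, $a_p^2$ and $n_p(n_p-1)$ up to $O(\eta)$. Admissibility means exactly that
\[
\tfrac14+n_p(n_p-1)-a_p^2>0 .
\]
Fix $\eta$ small. Apply Hardy's inequality to all but a small fixed fraction of $\int|v'|^2$, and use \eqref{eq:form2} and Young's inequality for the term containing $\zeta$. We obtain
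\begin{equation}\label{eq:gard}
\|\Phi\|_w\ls\|R_c\Phi\|_w^*+\|\Phi\|_{L^2(I_\eta)}+\sum_{p\in\cC_0}\|w\Phi/\rho\|_{L^2(|y-p|\le r_p/\eta)} .
\end{equation}

{\bf Step 2.} Proof of \eqref{eq:lap0}. If it fails, there are $\al_j$, $\delta_j\to0$, $c_j\in\Gamma_{\delta_j}$ and $\Phi_j$ with $\|\Phi_j\|_w=1$ for which the right side of \eqref{eq:lap0} tends to zero. Along a subsequence, one term of the sum in \eqref{eq:gard}, say at $p$, is bounded below. This forces $\al_jr_p$ to be bounded. The functions $\widetilde\Phi_j(Y)=r_p^{a_p-1/2}\Phi_j(p+r_pY)$ satisfy
\[
\int_{|Y|\le\eta_0/r_p}\langle Y\rangle^{2a_p}\big(|\widetilde\Phi_j'|^2+\langle Y\rangle^{-2}|\widetilde\Phi_j|^2\big)dY\ls1 .
\]
They are defined on intervals exhausting $\Omega$, where $\Omega=\R$, or a half-line if $p=\pm1$. Passing to a subsequence, we may assume that $\widetilde\Phi_j\rightharpoonup\widetilde\Phi\ne0$ in $H^1_{loc}(\overline\Omega)$, $\al_jr_p\to\al_*$ and $(c_j-c_0)/\delta_j\to c_*\ne0$. Also, $(u(p+r_pY)-c_0)/\delta_j\to U=\mu Y^{n_p}$ in $C^\infty_{loc}$.

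Near a zero of $U-c_*$, write the singular factor as a derivative of a logarithm, as in \eqref{eq:ibp}. The logarithms converge strongly in $L^2_{loc}$. Hence $\widetilde\Phi$ solves \eqref{eq:model}.

At infinity, the solutions of \eqref{eq:model} are spanned by two functions. If $\al_*>0$ they behave like $e^{\pm\al_*Y}$, because the potential is integrable there. If $\al_*=0$ they are $U-c_*$ and $(U-c_*)\int_Y^{\pm\infty}(U-c_*)^{-2}$. Since $\langle Y\rangle^{a_p-1}\widetilde\Phi\in L^2$ and $a_p>\frac12-n_p$, the growing solution is absent. Thus $\widetilde\Phi\in H^1_0(\Omega)$, which contradicts Lemma \ref{lem:model}.

{\bf Step 3.} Proof of \eqref{eq:lap}. If it fails, there is a sequence with $\delta_j\to0$, $\|\Phi_j\|_w=1$ and $\|R_{c_j}\Phi_j\|_w^*\to0$. By \eqref{eq:lap0}, $\|\Phi_j\|_{L^2(I_\eta)}\gtrsim1$. So $\al_j$ is bounded, and we may take it constant. A weak limit $\Phi\neq0$ in $H^1_{loc}(I\setminus\cC_0)$ solves $R_{c_0+i0}\Phi=0$ off $\cC_0$. By Fatou's lemma, $d^{a-1}\Phi\in L^2$. Lemma \ref{lem:uniq} gives a contradiction.
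\end{proof}

Until the end of Section \ref{sec:decay} we assume that $\cL$ has no embedded eigenvalues. Only finitely many weights will be used at each level $c_0$, and $\delta_0$ is chosen for all of them.

By \eqref{eq:lap} and the Fredholm alternative, $R_c:H^1_0\to H^{-1}$ is invertible for $c\in\Gamma_\delta$. Use conjugation, continuity in $c$ and the compactness of $\Ran u$. It follows that a neighborhood of $\Ran u$, independent of $\al$, contains no discrete eigenvalue. So $L$ has finitely many discrete eigenvalues, and none for large $\al$, since $\|u''A^{-1}\|\ls\al^{-2}$. Let $\Pi$ be the Riesz projection onto them. The condition $P_\cL\om_0=0$ means that $\Pi f=0$ for every $\al$.

\begin{lemma}\label{lem:cont}
Let $f\in H^1$, $g\in L^2$ and $\Phi(\cdot,c)=R_c^{-1}\big(\frac f{u-c}+g\big)$. Then
\begin{equation}\label{eq:basic}
\|\Phi\|_{\rho^{n-1}}\ls\|f\|_{H^1}+\|g\|_{L^2}\qquad(c\in\Gamma_\delta).
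\end{equation}
Moreover, $\Phi(y,c)$ extends continuously to $y\in I\setminus\cC$ and $c$ in the closed upper half-plane near $\Ran u$.
\end{lemma}

\begin{proof}
The bound follows from \eqref{eq:form} and \eqref{eq:lap}. As $c\to c_0$, the family $\Phi(\cdot,c)$ is therefore precompact in $C_{loc}(I\setminus\cC_0)$. The difference of two limit points vanishes by Lemma \ref{lem:uniq}. So the limit exists, and $c_0$ was arbitrary.
\end{proof}

\section{The inhomogeneous Rayleigh equation}\label{sec:inh}

For $y\in I\setminus\cC$ define
\[
Tf(y)=\Phi_f(y,u(y)+i0),\qquad \Lambda_1f=f-u''\,\overline{T\bar f},\qquad \Lambda_2\varphi=\varphi-T(u''\varphi).
\]
We keep $c_0$ fixed, and estimate these functions on the sets
\[
O_z=\{y\in U_z:|u(y)-c_0|\le2\delta_0\},\qquad z\in u^{-1}(c_0).
\]
For $q\in\{0,1,2\}$ and $\gamma=(\gamma_p)$ put
\[
\|F\|_{H^q_\gamma}=\sum_{i\le q}\|d^{\,i-\gamma-1/2}\pa^iF\|_{L^2}.
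\]
For $z\in\cZ$, use the coordinate $\xi=u(y)-c_0$ on $O_z$. Let $Y^0=L^2(O_z)$, $Y^1=W^{1,1}(O_z\setminus\{z\})$ and
\[
Y^2=\big\{a\,\xi\log|\xi|+F_1:\ a\in\mathbb C,\ F_1\in C(O_z)\cap W^{2,1}(O_z\setminus\{z\})\big\}.
\]
The norm in $Y^2$ is $|a|+\|F_1\|_{W^{2,1}(O_z\setminus\{z\})}$, and we call $a$ the logarithmic coefficient. Finally, let
\[
\|F\|_{\cB^q_\gamma}=\sum_{p\in\cC_0}\|F\|_{H^q_\gamma(O_p)}+\sum_{z\in\cZ}\|F\|_{Y^q(O_z)} .
\]
Note that $\cB^2_\gamma\subset\cB^1_\gamma$. Multiplication by $u''$ maps $H^q_\gamma$ to $H^q_{\gamma+n-2}$, and $\cB^q_\gamma$ to $\cB^q_{\gamma+n-2}$.

\begin{proposition}\label{prop:T}
Let $q\in\{0,1,2\}$ and $1-n_p<\beta_p<n_p$. Assume also that $\beta_p<n_p/2$ if $q=0$, and that $\beta_p>1$ if $q=2$. Put $\gamma=\beta+n-2$. For $f\in H^1\cap H^q$,
\[
\|Tf\|_{\cB^q_\beta}+\|\Lambda_1f\|_{\cB^q_\gamma}\ls\|f\|_{H^q_\gamma}+\mathbf 1_{q=2}\,\al\|f\|_{H^1}.
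\]
If $q=2$ and $f(\pm1)=0$, the logarithmic coefficients vanish.
\end{proposition}

\begin{proposition}\label{prop:K}
Let $k\in\{0,1,2\}$, and let $\varphi\in H^1_0$ be smooth. Then
\[
\|\Lambda_2\varphi\|_{\cB^k_{k-1/2}}\ls\|A^{k/2}\varphi\|_{L^2}.
\]
Moreover, $\Lambda_2\varphi$ vanishes on $\cE$, and its logarithmic coefficients are zero.
\end{proposition}

\subsection{Weights and boundary terms}
Fix $q,\beta$ as in Proposition \ref{prop:T} and a small $\nu>0$. Let $(\tau_0,\dots,\tau_q)$ equal
\[
(\tfrac12)\ \text{ if }q=0,\qquad(\nu,1-\nu)\ \text{ if }q=1,\qquad(\nu,\tfrac12,1-\nu)\ \text{ if }q=2,
\]
and put
\[
w_j=\rho^{1/2-\beta}m^j(\delta/m)^{\tau_j},\qquad 0\le j\le q .
\]
The weight $w_j$ is admissible if and only if $1-n_p<\beta_p-n_p(j-\tau_j)<n_p$. Our assumptions on $\beta$ ensure this for small $\nu$. We have $w_j/m\ls w_{j-1}$, and
\[
w_j\approx r_p^{1/2-\beta_p}\delta^j\ \text{ for }|y-p|\ls r_p,\qquad w_j\approx\delta^{\tau_j}\ \text{ on }U_z,\ z\in\cZ .
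\]

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For $\sigma\in\cE$ put
\[
\chi_\sigma=e^{-\al|y-\sigma|}\chi\Big(\frac{y-\sigma}{\eta_0}\Big),\qquad \|v\|_\sigma=\|v'\|_{L^2(U_\sigma)}+\al\|v\|_{L^2(U_\sigma)} .
\]
Then $|\chi_\sigma'|\ls\al$ and $|A\chi_\sigma|\ls1$. By \eqref{eq:ibp}, for a fixed smooth function $\mathfrak a$,
\begin{equation}\label{eq:bd}
\Big|\int\frac{\mathfrak a\chi_\sigma v}{u-c}\Big|\ls\|v\|_\sigma\ \text{ if }v(\sigma)=0,\qquad
\Big|\int\frac{u''\chi_\sigma^2}{u-c}\Big|\ls\al+|\log\delta| .
\end{equation}
In particular $\|R_c\chi_\sigma\|^*_w\ls w(\sigma)$.

For $\Psi\in H^2$ vanishing on $\{\pm1\}\setminus\cE$, set
\[
\Psi^\circ=\Psi-\sum_{\sigma\in\cE}\Psi(\sigma)\chi_\sigma,\qquad \tn\Psi_w=\|\Psi^\circ\|_w+\sum_{\sigma\in\cE}w(\sigma)|\Psi(\sigma)| .
\]
For admissible $w$ we have
\begin{gather}
\tn\Psi_w\ls\|R_c\Psi\|_w^*+\sum_{\sigma\in\cE}w(\sigma)|\Psi(\sigma)|,\label{eq:lapb}\\
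|\Psi(y)|\ls\rho^{1/2}w^{-1}\tn\Psi_w,\label{eq:trace}\\
|\Psi'(\sigma)|\ls(\al+|\log\delta|)|\Psi(\sigma)|+\|\Psi^\circ\|_\sigma+\Big|\int\chi_\sigma R_c\Psi\Big| .\label{eq:neu}
\end{gather}
The first is \eqref{eq:lap} for $\Psi^\circ$. The second is Sobolev's inequality on a cell. The third follows from Green's identity for $\int\chi_\sigma A\Psi$ and \eqref{eq:bd}.

Let $E_\sigma=\chi_\sigma-R_c^{-1}R_c\chi_\sigma$. This is the solution of $R_cE_\sigma=0$ that equals $1$ at $\sigma$ and $0$ at $-\sigma$. Lemma \ref{lem:cont} applies to $E_\sigma-\chi_\sigma$, and $\tn{E_\sigma}_w\ls w(\sigma)$ for admissible $w$.

\subsection{Derivatives along the critical layer}
Let $D=\pa_c+b\pa_y$ and $Z=\pa_y/u'$. Then $D$ maps $S(M)$ to $S(M/m)$, and $D\frac1{u-c}=\frac{\mathfrak g}{u-c}$.

Let $\phi\in H^1_0$ be smooth, independent of $c$, and zero on $U_z$ for $z\in\cZ$. We take $\phi=0$ except in the proof of Proposition \ref{prop:K}. Put $\Psi=\Phi_f-\phi$ and
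\[
\cS_j=\sum_{i\le j}\|D^i(R_c\Psi)\|^*_{w_i},\qquad \cH_j=\sum_{\sigma\in\cE}\Big|\int\frac{\chi_\sigma Z^jf}{u-c}dy\Big| .
\]
Since $\operatorname{Im}c>0$, $\Psi$ is holomorphic in $c$ with values in $H^{q+2}$. This justifies the computations below.

\begin{lemma}\label{lem:comm}
For $c\in\Gamma_\delta$ we have $\|\Psi\|_{w_0}\ls\cS_0$. If $q\ge1$, then
\[
\tn{D\Psi}_{w_1}\ls\cS_1+\delta^{1/2}\cH_0 .
\]
If $q=2$, then $\tn{DE_\sigma}_{w_1}\ls\al\delta^\nu$ and
\[
\Big|\!\Big|\!\Big|D^2\Psi-\sum_{\sigma\in\cE}\frac{f(\sigma)E_\sigma}{u'(\sigma)^2(c_0-c)}\Big|\!\Big|\!\Big|_{w_2}\ls\cS_2+\delta^{1/2}\big(\cH_1+\al\cH_0+\al\|f\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:lap}. Let
\[
\cM_1=[R_c,D]=-2b'\pa_y^2-b''\pa_y-\frac{bu'''+\mathfrak gu''}{u-c},\qquad \cM_2=[D,\cM_1].
\]
By \eqref{eq:symb}, $\cM_j=\mathfrak a_2\pa_y^2+\mathfrak a_1\pa_y+\mathfrak a_0/(u-c)$ with
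\[
\mathfrak a_2\in S(m^{-j}),\qquad \mathfrak a_1\in S(m^{-j}\rho^{-1}),\qquad \mathfrak a_0\in S(m^{1-j}\rho^{-2}).
\]
One integration by parts and \eqref{eq:form} give $\|\cM_jv\|^*_w\ls\|v\|_{w/m^j}$ for $v\in H^1$. We have
\begin{align*}
R_cD\Psi&=D(R_c\Psi)+\cM_1\Psi,\\
R_cD^2\Psi&=D^2(R_c\Psi)+2\cM_1D\Psi+\cM_2\Psi .
\end{align*}
Since $b=0$ near $\{\pm1\}\setminus\cE$, the functions $D^j\Psi$ vanish there.

At $\sigma\in\cE$ we have $D\Psi=b\Psi'$, and \eqref{eq:neu} gives
\begin{equation}\label{eq:neu0}
|\Psi'(\sigma)|\ls\|\Psi\|_\sigma+\cH_0 .
\end{equation}
Since $\delta^{\tau_1}\|\Psi\|_\sigma\ls\|\Psi\|_{w_0}$ and $\tau_1\ge\frac12$, the bound for $D\Psi$ follows from \eqref{eq:lapb}.

Let $q=2$. We have $R_cDE_\sigma=\cM_1E_\sigma$ and $\|E_\sigma\|_{w_0}\ls\al\delta^\nu$. By \eqref{eq:neu}, $|E_\sigma'|\ls\al+|\log\delta|$ on $\cE$. So \eqref{eq:lapb} gives the bound for $DE_\sigma$.

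Next, $\Psi(\sigma,c)=0$ for all $c$, and the equation gives $\Psi''(\sigma)=-f(\sigma)/(c_0-c)$. A direct computation shows that at $\sigma$,
\[
D^2\Psi=2b(D\Psi)'-bb'\Psi'-b^2\Psi''=\frac{f(\sigma)}{u'(\sigma)^2(c_0-c)}+2b(D\Psi)'-bb'\Psi' .
\]
The first term on the right is removed by the multiple of $E_\sigma$. Integration by parts and \eqref{eq:bd} give $|\int\chi_\sigma\cM_1\Psi|\ls|\Psi'(\sigma)|+\al\|\Psi\|_\sigma$. Hence \eqref{eq:neu} yields
\[
|(D\Psi)'(\sigma)|\ls(\al+|\log\delta|)|\Psi'(\sigma)|+\|(D\Psi)^\circ\|_\sigma+\cH_1+\al\|\Psi\|_\sigma .
\]
We also have
\[
\|\cM_1D\Psi\|^*_{w_2}\ls\|(D\Psi)^\circ\|_{w_1}+\al\delta^{\tau_2}\sum_{\sigma\in\cE}|\Psi'(\sigma)|,\qquad \|\cM_2\Psi\|^*_{w_2}\ls\cS_0 .
\]
Finally, $\delta^{\tau_2}(\al+|\log\delta|)\ls\al\delta^{1/2}$, and $\|\Psi\|_\sigma\ls\|f\|_{H^1}$ by \eqref{eq:basic}. The last assertion now follows from \eqref{eq:lapb} and \eqref{eq:neu0}.
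\end{proof}

\subsection{Square summation}
Let $J_\delta=\{\lambda\in\R:\delta\le|\lambda-c_0|\le2\delta\}$. For small $\ep>0$ and a quantity $X=X(\delta,c)$, put
\[
\av X^2=\sum_{\delta=2^{-i}\delta_0\ge\ep}\ \frac1\delta\int_{J_\delta}|X(\delta,\lambda+i\ep)|^2d\lambda .
\]
All bounds below are uniform in $\ep$.

\begin{lemma}\label{lem:source}
If $\phi=0$, then $\av{\cS_q}\ls\|f\|_{H^q_\gamma}$. Also, $\av{\delta^{1/2}\cH_j}\ls\sum_{\sigma\in\cE}\|f\|_{H^j(U_\sigma)}$.
\end{lemma}

\begin{proof}
We use the $L^2$ bound for the Cauchy integral. After the substitution $u(y)\mapsto y$, it gives on a layer interval $Q$
\begin{equation}\label{eq:hilb}
\int_\R\Big|\int_Q\frac{F\,dy}{u-\lambda-i\ep}\Big|^2d\lambda\ls\frac\rho m\|F\|^2_{L^2(Q)} .
\end{equation}
This proves the second assertion.

For the first, write $D^j\frac f{u-c}=\frac{F_j}{u-c}$ with $F_j=(D+\mathfrak g)^jf$. On the cores $b=0$, and off the cores $\rho\approx d$. Hence $|F_j|\ls m^{-j}G$, where $G=\sum_{i\le q}d^i|\pa^if|$. On the layer intervals, $F_j=Z^jf$ does not depend on $c$. Let $\varphi\in H^1_0$ and $\|\varphi\|_{1/w_j}\le1$. We split $\int F_j\varphi/(u-c)$ into four parts.

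\emph{The cores.} Here $|F_j|\ls\delta^{-j}|f|$ and $|\varphi|\ls r_p^{1/2}w_j$. The contribution is at most a constant times
\begin{equation}\label{eq:core}
r_p^{-\gamma_p-1}\int_{|y-p|\le\kappa r_p}|f|\,dy .
\end{equation}
Since $\gamma_p>-1$, Hardy's inequality bounds the $\ell^2$ sum of these numbers over $\delta$ by $\|f\|_{H^0_\gamma}$.

\emph{The complement of the cores and the layer intervals.} Here $|u-c|\approx m$. The contribution is bounded by $\|w_j\rho F_j/m\|_{L^2}$ over this set, hence by
\begin{equation}\label{eq:off}
\big\|(\delta/d^n)^{\tau_j}d^{-\gamma-1/2}G\big\|_{L^2(I\setminus\text{cores})} .
\end{equation}
A point $y$ lies off the cores only if $\delta\ls d^n(y)$. So the $\ell^2$ sum of \eqref{eq:off} is $\ls\|f\|_{H^q_\gamma}$.

\emph{Layer intervals $Q$ near $\cC_0$.} Write $\varphi=(\varphi-\varphi(y_*))+\varphi(y_*)$. By \eqref{eq:layer} and Hardy's inequality,
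\begin{equation}\label{eq:split}
\Big|\int_Q\frac{F_j\varphi}{u-c}\Big|\ls w_j\Big(\frac\rho m\|F_j\|_{L^2(Q)}+\rho^{1/2}\Big|\int_Q\frac{F_j}{u-c}\Big|\Big).
\end{equation}
Since $m\approx\delta$ on $Q$, \eqref{eq:hilb} bounds the $L^2(J_\delta,d\lambda/\delta)$ norm of the right side by \eqref{eq:off}.

\emph{Layer intervals $Q$ around $z\in\cZ$.} Inequality \eqref{eq:split} still holds. Now $w_j\approx\delta^{\tau_j}$ and $\rho\approx m\approx1$, while $Q$ and $F_j$ do not depend on $\delta$. If $\tau_j\ge\frac12$, then \eqref{eq:hilb} bounds $\av\cdot$ of the right side by $\|Z^jf\|_{L^2(Q)}$. The only other case is $j=0$ and $q\ge1$. There we integrate by parts against $\log(u-c)$, using $\varphi(\pm1)=0$. This gives the summable bound $\delta^\nu\|f\|_{H^1(Q)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:T}]
It suffices to estimate $Tf$. Let $T_\ep f(y)=\Phi_f(y,u(y)+i\ep)$. If $\lambda=u(y)\in J_\delta$, then $y$ lies in a layer interval, and
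\[
Z^jT_\ep f(y)=(D^j\Phi_f)(y,\lambda+i\ep).
\]
By Lemmas \ref{lem:comm} and \ref{lem:source}, the quantities $\av{\tn{D^j\Phi_f}_{w_j}}$, $j\le q$, are bounded by the right side of the proposition. For $j=2$ this holds after the terms with $E_\sigma$ are subtracted. We leave those terms aside for the moment.

On $O_p$, \eqref{eq:trace} gives
\[
\delta^j|Z^jT_\ep f|\ls d^\beta\tn{D^j\Phi_f}_{w_j}.
\]
Since $|u'|\approx\delta/d$ and $d\lambda/\delta\approx dy/d$, this is the $H^q_\beta(O_p)$ estimate. On $O_z$, $z\in\cZ$, it gives
\[
|\pa_\xi^jT_\ep f|\ls\delta^{-\tau_j}\tn{D^j\Phi_f}_{w_j}.
\]
For $q=0$ this is an $L^2$ bound, because $\tau_0=\frac12$. For $q\ge1$ it is an $L^1$ bound by the Cauchy--Schwarz inequality, because $\tau_j<1$. By Lemma \ref{lem:cont} and weak lower semicontinuity on each $J_\delta$, these bounds pass to the limit $\ep\to0$.

It remains to treat the terms with $E_\sigma$ when $q=2$. On $O_p$, \eqref{eq:trace} with $w=\rho^{1/2-\beta}$ gives $|E_\sigma|\ls d^\beta$. So they contribute $O(\delta d^\beta|f(\sigma)|)$ to $\delta^2Z^2T_\ep f$, which is square summable. On $O_z$, the function $E_\sigma(y,u(y)+i0)$ is bounded, and it is continuous by Lemma \ref{lem:cont}. Its derivative is $O(\al|\xi|^{-1/2})$ by Lemma \ref{lem:comm} and \eqref{eq:trace}. Therefore, for $\xi\ne0$,
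\[
\pa_\xi^2Tf=\frac a\xi+F,\qquad a=-\sum_{\sigma\in\cE}\frac{f(\sigma)}{u'(\sigma)^2}E_\sigma(z,c_0+i0),
\]
where $|a|+\|F\|_{L^1}$ obeys the required bound. Since $Tf$ is continuous at $z$, this is the $Y^2$ estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
The last two assertions follow from $\varphi(\pm1)=0$. Take $q=k$ and $\beta=k-\frac12$. For $k=0$ the estimate is Proposition \ref{prop:T} applied to $u''\varphi$.

Let $k\ge1$, and normalize $\|A^{k/2}\varphi\|_{L^2}=1$, so that $\sum_{i\le k}\al^{k-i}\|\pa^i\varphi\|_{L^2}\ls1$. With $h=\eta_0/\al$, put
\begin{equation}\label{eq:taylor}
\varphi_p=\chi\Big(\frac{y-p}h\Big)\sum_{i<k}\varphi^{(i)}(p)(y-p)^i,\qquad \varphi_0=\varphi-\sum_{p\in\cC_0}\varphi_p .
\end{equation}
These functions lie in $H^1_0$, even if $p=\pm1$. Interpolation gives $|\pa^i\varphi_p|\ls h^{\beta-i}$. Hence $\|A^{k/2}\varphi_p\|_{L^2}\ls1$, and the same holds for $\varphi_0$. By Hardy's inequality, $\|\varphi_0\|_{H^k_\beta}\ls1$. So Proposition \ref{prop:T} gives the estimate for $\varphi_0$.

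For $\varphi_p$, apply Lemma \ref{lem:comm} with $f=u''\varphi_p$. Choose $\phi=\varphi_p$ if $\kappa r_p\le h$, and $\phi=0$ otherwise. In the second case $\varphi_p$ is supported in the core. So in both cases $\Psi=\Phi_f-\varphi_p$ on the layer intervals, and its trace on the critical layer is $-\Lambda_2\varphi_p$. Moreover $\cH_j=0$, $f$ vanishes on $\cE$, and $\al\|f\|_{H^1}\ls1$ if $k=2$.

In the first case $R_c\Psi=-A\varphi_p$, and $\rho\ls h$ on its support. Thus $|D^jA\varphi_p|\ls m^{-j}h^{\beta-2}$. Since $\beta\le\frac32$ and $\nu$ is small,
\[
\cS_k\ls h^{\beta-2}\big\|\rho^{3/2-\beta}(\delta/m)^\nu\big\|_{L^2(|y-p|\le h)}\ls(r_p/h)^{n_p\nu}.
\]
In the second case, \eqref{eq:core} gives $\cS_k\ls(h/r_p)^{\beta+n_p-1}$. Both bounds are square summable over $\delta$, uniformly in $h$. We conclude as in the proof of Proposition \ref{prop:T}.
\end{proof}

\section{Decay estimates of the velocity}\label{sec:decay}

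\subsection{Representation formula}

\begin{lemma}\label{lem:rep}
Let $f\in H^1$, and let $\varphi=A^{-1}g$ with $g\in C_c^\infty((-1,1)\setminus\cC)$. Then
\begin{equation}\label{eq:rep}
\langle e^{-isL}(1-\Pi)f,\varphi\rangle=\int_Ie^{-isu}\Lambda_1f\,\Lambda_2\varphi\,dy .
\end{equation}
\end{lemma}

\begin{proof}
The left side equals $-\frac1{2\pi i}\oint e^{-isc}\langle\Phi_f(\cdot,c),g\rangle dc$, over a contour close to $\Ran u$. Let $\Phi_\pm=\Phi_f(\cdot,\lambda\pm i0)$. By Lemma \ref{lem:cont} and conjugation, we may shrink the contour and obtain
\[
\frac1{2\pi i}\int_{\Ran u}e^{-is\lambda}\langle\Phi_+-\Phi_-,g\rangle\,d\lambda .
\]
For $\lambda\notin u(\cC\cup\{\pm1\})$ we have $\Phi_\pm\in H^1_0$, and subtracting their equations gives
\[
R_{\lambda+i0}(\Phi_+-\Phi_-)=2\pi i\sum_{u(z)=\lambda}\frac{(f-u''\Phi_-)(z)}{|u'(z)|}\delta_z .
\]
The function $K=\varphi-\Phi_{u''\varphi}(\cdot,\lambda+i0)\in H^1_0$ solves $R_{\lambda+i0}K=g$. Since $R_{\lambda+i0}$ is symmetric for the bilinear pairing,
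\[
\langle\Phi_+-\Phi_-,g\rangle=2\pi i\sum_{u(z)=\lambda}\frac{\Lambda_1f(z)\,\Lambda_2\varphi(z)}{|u'(z)|}.
\]
Proposition \ref{prop:T} with $q=0$ and $\beta=\frac32-n$, and Proposition \ref{prop:K} with $k=0$, apply at every level. By compactness of $\Ran u$ they give
\begin{equation}\label{eq:L2}
\|\Lambda_1f\|_{L^2}\ls\|f\|_{L^2},\qquad\|\Lambda_2\varphi\|_{L^2}\ls\|\varphi\|_{L^2}.
\end{equation}
So we may change variables from $\lambda$ to $z$.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $\vartheta\in C_c^\infty(c_0-2\delta_0,c_0+2\delta_0)$ and $q\in\{1,2\}$. Let $F\in\cB^q_\gamma$ and $G\in\cB^q_{\gamma'}$, and assume that
\[
\theta_p:=\frac{\gamma_p+\gamma'_p+1}{n_p}\in[0,q]\qquad(p\in\cC_0).
\]
If $q=2$, assume also that $G$ vanishes on $\cE$ and has zero logarithmic coefficients. Then for $s\ge1$ and $\theta=\min\{q,\min_p\theta_p\}$,
\[
\Big|\int e^{-isu}\vartheta(u)FG\,dy\Big|\ls s^{-\theta}\|F\|_{\cB^q_\gamma}\|G\|_{\cB^q_{\gamma'}} .
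\]
\end{lemma}

\begin{proof}
On $O_p$ use a smooth dyadic partition in $|y-p|\approx\varrho$. Estimate each piece directly, or after $q$ integrations by parts. This gives the bound
\[
\varrho^{n_p\theta_p}\min\{1,(s\varrho^{n_p})^{-q}\}F_\varrho G_\varrho\le s^{-\theta_p}F_\varrho G_\varrho,
\]
where $F_\varrho,G_\varrho$ are the norms of $F,G$ on the piece. Sum by the Cauchy--Schwarz inequality.

On $O_z$, $z\in\cZ$, we need the Fourier transform in $\xi$ of $FG_1$, where $G_1=\vartheta(u)G/|u'|$. If $q=1$, the extension of $FG_1$ by zero has bounded variation, which gives $O(s^{-1})$.

If $q=2$, let $a$ be the logarithmic coefficient of $F$. Then
\[
FG_1=aG_1(z)\,\chi(\xi/\delta_0)\,\xi\log|\xi|+F_2,
\]
where $F_2$ is continuous, compactly supported, and in $W^{2,1}$ on each side of $0$. If $z\in\cE$, then $G_1(z)=0$, so the first term is absent and $F_2$ extends continuously by zero. Two integrations by parts give $O(s^{-2})$ for $F_2$. The same bound holds for the first term, since the Fourier transform of $\mathrm{p.v.}\,1/\xi$ is bounded.
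\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The test functions in Lemma \ref{lem:rep} are dense in the domain of $A^{k/2}$ for $k=0,1,2$. By \eqref{eq:rep} and \eqref{eq:L2},
\begin{equation}\label{eq:bdd}
\|e^{-isL}(1-\Pi)\|_{L^2\to L^2}\ls1\qquad(s\in\R).
\end{equation}
In particular $\|V\|_{L^2}\ls\al^{-1}\|f\|_{L^2}$, which gives parts 1 and 2 for $t\le1$. For $t\ge1$ it suffices to prove, for $k=1,2$ and $s\ge1$,
\begin{equation}\label{eq:goal}
\|A^{-k/2}e^{-isL}(1-\Pi)f\|_{L^2}\ls\|f\|_{H^k}\times
\begin{cases}\al^{k-1/2}s^{-k},&u\in\cK,\\ s^{-(2k+1)/(2N)},&u\notin\cK,\end{cases}
\end{equation}
and then to sum over $\al$ with $s=\al t$.

Normalize $\|f\|_{H^k}=\|A^{k/2}\varphi\|_{L^2}=1$. Insert in \eqref{eq:rep} a finite partition of unity $\sum\vartheta(u)$, where each $\vartheta$ is as in Lemma \ref{lem:osc} for some level $c_0$. We estimate one term. By Proposition \ref{prop:K}, $G=\Lambda_2\varphi$ is bounded in $\cB^k_{k-1/2}$ and satisfies the extra hypotheses of Lemma \ref{lem:osc}.

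{\bf Step 1.} The case $u\in\cK$. Define $\varphi_p$ by \eqref{eq:taylor} with $f/u''$ in place of $\varphi$. Since $p$ is interior, $\varphi_p\in H^1_0$. Put $f_0=f-u''\sum_{p\in\cC_0}\varphi_p$. We have $|\pa^i\varphi_p|\ls\al^i$, and $f_0$ vanishes to order $k$ on $\cC_0$. By Hardy's inequality,
\[
\|A^{k/2}\varphi_p\|_{L^2}+\|f_0\|_{H^k_{k-1/2}}+\mathbf 1_{k=2}\,\al\|f_0\|_{H^1}\ls\al^{k-1/2}.
\]
Apply Proposition \ref{prop:T} to $f_0$, with $q=k$ and $\beta=\gamma=k-\frac12$. Apply Proposition \ref{prop:K} to $\Lambda_1(u''\varphi_p)=u''\overline{\Lambda_2\bar\varphi_p}$. Together they give $\|\Lambda_1f\|_{\cB^k_{k-1/2}}\ls\al^{k-1/2}$. Lemma \ref{lem:osc} with $\theta_p=k$ yields \eqref{eq:goal}.

{\bf Step 2.} The case $u\notin\cK$. If $k=2$ and $s\le\al^N$, then \eqref{eq:goal} follows from the case $k=1$, because $\|A^{-1/2}\|\le\al^{-1}\le s^{-1/N}$. So for $k=2$ we may assume $s\ge\al^N$. Put
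\[
r=\eta_0s^{-1/N},\qquad f_{in}=f\sum_{p\in\cC_0}\chi\Big(\frac{y-p}r\Big),\qquad f_{out}=f-f_{in}.
\]

For $f_{in}$ take $q=1$ and $\beta=\frac32-n$, so that $\gamma=-\frac12$. Then
\[
\|f_{in}\|_{H^1_{-1/2}}=\|f_{in}\|_{L^2}+\|d\,f_{in}'\|_{L^2}\ls r^{1/2},\qquad \theta_p=k/n_p\in[k/N,1].
\]
Proposition \ref{prop:T} and Lemma \ref{lem:osc} bound its contribution by $s^{-k/N}r^{1/2}\approx r^{k+1/2}$.

For $f_{out}$ take $q=k$ and $\gamma=nk-k-\frac12$. This means $\beta=\frac12$ if $k=1$, and $\beta=n-\frac12$ if $k=2$. Both choices are allowed, and $\theta_p=k$. We have $d\gtrsim r$ on the support of $f_{out}$, and $n_pk-k\ge1$. Using $\|f\|_{L^\infty}\ls1$ for the terms with no derivative on $f$, we get
\[
\|f_{out}\|_{H^k_\gamma}=\sum_{i\le k}\|d^{\,i+k-nk}\pa^if_{out}\|_{L^2}\ls r^{k+1/2-Nk}.
\]
For $k=2$ we also have $\al\|f_{out}\|_{H^1}\ls r^{-3/2}\le r^{5/2-2N}$. So the contribution of $f_{out}$ is $\ls s^{-k}r^{k+1/2-Nk}\approx r^{k+1/2}$. This proves \eqref{eq:goal}.

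{\bf Step 3.} Scattering. The two-sided bound in part 3 is \eqref{eq:bdd} for $s$ and $-s$. Let $f_1$ be smooth and vanish near $\cC$. The estimate for $f_{out}$ applies to $f_1$ with $r$ fixed. So the solution with data $(1-\Pi)f_1$ has $\|\psi(s)\|_{L^2}=O(s^{-2})$, and \eqref{eq:duh} shows that $e^{isu}\om(s)$ converges in $L^2$. Such data are dense in $\ker\Pi$. By \eqref{eq:bdd}, the convergence extends to all of $\ker\Pi$, and then to the sum over $\al$. \qed

\section{Optimality of the rates and of the hypotheses}

We first record a simple fact. Let $\ell$ be a linear functional on $H^1$ with $\ell\circ(L-c_0)=0$ for some $c_0\in\Ran u$. Then $\ell$ vanishes on all discrete modes, because $L-c_0$ maps each discrete generalized eigenspace onto itself. This applies to $\ell(f)=f(p)$ and $c_0=u(p)$ whenever $u''(p)=0$ or $p=\pm1$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By part 3 of Theorem \ref{thm:main}, $e^{isu}\om(s)\to\om_\infty\ne0$ in $L^2$. Choose $\varphi\in C_c^\infty(-1,1)$ with $\langle\om_\infty,\varphi\rangle\neq0$. Then $\langle\om(s),e^{isu}\varphi\rangle$ stays away from zero for large $s$, while $\|A^{k/2}(e^{isu}\varphi)\|_{L^2}=O(s^k)$. This proves part 1.

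For part 2, the fact above shows that $(1-\Pi)f$ and $f$ have the same value at $p$. So the required data exist. Normalize $\|f\|_{H^2}=1$, and apply Lemma \ref{lem:low} with $n=N$ and $\varrho=\ep s^{-1/N}$.

If $N\ge3$, then \eqref{eq:goal}, \eqref{eq:bdd} and interpolation give $\|\psi(s')\|_{L^\infty}\ls s'^{-2/N}$ for all $s'>0$. The last term in the lemma is then $O(\varrho^{N-2}s^{1-2/N})=O(\ep^{N-2})$. If $N=2$, then $p=\pm1$, so $|\psi(s',y)|\ls|y-p|^{1/2}s'^{-3/4}$. The last term is then $O(\varrho^{1/2}s^{1/4})=O(\ep^{1/2})$.

Fix $\ep$ small in terms of $|f(p)|$. For large $s$ we get $\|V\|_{L^2}\gtrsim|f(p)|\varrho^{3/2}$ and $\|\psi\|_{L^2}\gtrsim|f(p)|\varrho^{5/2}$, which is part 2.

For the last assertion take $f=1$ and $\al$ large, so that $\Pi=0$. If $u\notin\cK$, it follows from part 2. Let $u\in\cK$ and $p\in\cC$. Since $\|A^{-1}\|_{L^\infty\to L^\infty}\le\al^{-2}$, \eqref{eq:duh} and Gronwall's inequality give $\|\psi(s)\|_{L^\infty}\ls\al^{-2}$ for $s\le\al^2$. Apply Lemma \ref{lem:low} with $n=2$, $\varrho=1/\al$ and $s=\ep\al^2$, where $\ep$ is small and fixed. At $t=\ep\al$ it gives $t\|V\|_{L^2}\gtrsim\al^{-1/2}$ and $t^2\|V^2\|_{L^2}\gtrsim\al^{1/2}$.
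\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Constants may now depend on $\al$ and $f$. Suppose that $\|\psi(s)\|_{L^2}\ls(1+s)^{-\gamma}$ for some $\gamma\in(0,1)$. We show that $\ell(f)=0$.

{\bf Case 1.} Some $p\in\cC$ has infinite order. Take $\ell(f)=f(p)$. For every $n\ge4$, Lemma \ref{lem:low} applies with $\varrho=s^{-1/(n-3)}$ and $s$ large, and its error terms are $O(\varrho^{1/2})$. If $f(p)\ne0$, we get $\|\psi(s)\|_{L^2}\gtrsim s^{-5/(2n-6)}$ for large $s$. This is impossible when $n$ is large.

{\bf Case 2.} The profile is of finite type, and $c_0$ is an embedded eigenvalue with eigenfunction $\psi_*$. Take
\[
\ell(f)=\int\frac{\psi_*f}{u-c_0-i0}\,dy .
\]
This is a nonzero bounded functional on $H^1$. Definition \ref{def:emb} with $\varphi=A^{-1}f$ says that $\ell((L-c_0)f)=0$. So $\ell$ vanishes on the discrete modes.

We may assume that $\gamma<1/(4n_p)$ for all $p\in\cC$. Let $c=c_0+i\ep$ and $\delta=\ep$. By \eqref{eq:duh}, $\|\om(s)\|_{L^2}\ls1+s$. Hence $\Phi=i\int_0^\infty e^{isc}\psi(s)ds$ solves \eqref{eq:ray}, and $\|\Phi\|_{L^2}\ls\ep^{\gamma-1}$. The weight $w=\rho^{-3/4}$ is admissible, and \eqref{eq:form} gives $\|f/(u-c)\|_w^*\ls\ep^{\gamma-1}$. The unconditional estimate \eqref{eq:lap0} yields
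\[
\|\Phi\|_w\ls\ep^{\gamma-1}.
\]
Test the equation for $\Phi$ with $\psi_*$, and the equation for $\psi_*$ with $\Phi$. Subtracting gives
\begin{equation}\label{eq:pair}
\int\frac{\psi_*f}{u-c}\,dy=\int u''\psi_*\Phi\Big(\frac1{u-c}-\frac1{u-c_0-i0}\Big)dy .
\end{equation}
The left side tends to $\ell(f)$ as $\ep\to0$. Split the right side with fixed cutoffs around the points of $\cZ$.

Away from $\cZ$, we have $|u-c|\approx m$ and $\psi_*/(u-c_0)$ is bounded. So the integrand is $O(\ep\rho^{-2}|\Phi|)$. Since $\rho^{-1/4}$ is bounded in $L^2$, this part is $O(\ep\|\Phi\|_w)=O(\ep^\gamma)$.

Near $z\in\cZ$, put $F=(u''\Phi-f)/u'$. The equation reads
\[
\big(\Phi'-F\log(u-c)\big)'=\al^2\Phi-F'\log(u-c).
\]
Hence $\|\Phi\|_{W^{1,l}(U_z)}\ls\ep^{\gamma-1}$ for every finite $l\ge2$. In the same way $\psi_*\in W^{1,l}(U_z)$. By scaling, with $l'$ the conjugate exponent,
\[
\|\log(u-c)-\log(u-c_0-i0)\|_{L^{l'}(U_z)}\ls\ep^{1-1/l}.
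\]
One integration by parts bounds this part of \eqref{eq:pair} by $C\ep^{\gamma-1/l}$. Choosing $l>1/\gamma$ and letting $\ep\to0$, we obtain $\ell(f)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} D. Albritton and R. Beekie, \emph{Sharp uniform-in-diffusivity mixing rates for passive scalars in parallel shear flows}, arXiv:2511.18536.

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015), 195--300.

\bibitem{BCJ} R. Beekie, S. Chen and H. Jia, \emph{Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows}, arXiv:2610.08912.

\bibitem{BG1} D. Bian and E. Grenier, \emph{Asymptotic behavior of solutions of the linearized Euler equations near a shear layer}, arXiv:2403.13549.

\bibitem{BG2} D. Bian and E. Grenier, \emph{Singularities of Rayleigh equation}, arXiv:2408.00977.

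\bibitem{BoM} F. Bouchet and H. Morita, \emph{Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations}, Physica D 239 (2010), 948--966.

\bibitem{CZ} M. Coti Zelati and C. Zillinger, \emph{On degenerate circular and shear flows: the point vortex and power law circular flows}, Comm. Partial Differential Equations 44 (2019), 110--155.

\bibitem{Fj} R. Fj{\o}rtoft, \emph{Application of integral theorems in deriving criteria of stability for laminar flows and for the baroclinic circular vortex}, Geofys. Publ. 17 (1950), no. 6.

\bibitem{IIJ} A. D. Ionescu, S. Iyer and H. Jia, \emph{On the stability of shear flows in bounded channels, II: non-monotonic shear flows}, arXiv:2301.00288.

\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Linear vortex symmetrization: the spectral density function}, Arch. Ration. Mech. Anal. 246 (2022), 61--137.

\bibitem{Jia} H. Jia, \emph{Linear inviscid damping near monotone shear flows}, arXiv:1902.06849.

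\bibitem{LRWZ} H. Li, S. Ren, Y. Wang and G. Zhang, \emph{Instability of shear flows with neutral embedded eigenvalues}, arXiv:2602.07807.

\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024), 1093--1175.

\bibitem{Orr} W. M'F. Orr, \emph{The stability or instability of the steady motions of a perfect liquid and of a viscous liquid}, Proc. Roy. Irish Acad. A 27 (1907), 9--68.

\bibitem{WZZ1} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping for a class of monotone shear flow in Sobolev spaces}, Comm. Pure Appl. Math. 71 (2018), 617--687.

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019), Paper No. 3; arXiv:1704.00428.

\bibitem{WZZ2} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and enhanced dissipation for the Kolmogorov flow}, Adv. Math. 362 (2020), 106963.

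\end{thebibliography}

\end{document}
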